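\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark*}[thm*]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}

\title{The $6\pi$ theorem for minimal discs in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a real-analytic Jordan curve in $\R^n$ of total curvature at most $6\pi$ bounds only finitely many minimal discs, unstable and branched ones included. This was known for $n=3$, by work of Nitsche and Beeson that depends on codimension one. More generally, we show that the minimal discs spanning an analytic curve can form a set of dimension $k\geq 1$ only if the total curvature exceeds $2\pi(k+2)$. Otherwise the set would carry a homology class that can only be removed by a disc of Morse index $k+1$, and such discs are excluded by means of a first order operator on the boundary circle.
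\end{abstract}

\maketitle

\section*{Introduction}

This paper is about the size of the solution set of Plateau's problem for a fixed curve. For a generic curve in $\R^n$ there are finitely many minimal discs, by the index theorem of B\"ohme--Tromba \cite{BT}. Much less can be said about a given curve. Tomi \cite{Tomi} showed that an analytic curve in $\R^3$ bounds finitely many discs of least area. On the other hand, a smooth curve in $\R^3$ can bound a one-parameter family of minimal discs, according to the recent preprint \cite{family}.

The classical way of controlling all solutions, stable or not, is through the total curvature $\kappa(\Gamma)$ of the curve $\Gamma$. For analytic curves in $\R^3$, Nitsche proved uniqueness when $\kappa(\Gamma)\leq 4\pi$, see \cite{Ni73}. He proved finiteness when $\kappa(\Gamma)\leq 6\pi$, provided that $\Gamma$ bounds no branched disc, see \cite{Ni78}. The proviso was removed by Beeson \cite{Bee}, and the result is known as the $6\pi$ theorem.

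These proofs follow the scheme of \cite{Tomi}. An infinite solution set is shown to contain a closed loop. The bound on the Gauss image makes the normal velocity of the loop a first eigenfunction of the scalar Jacobi operator, so it has a sign. The enclosed volume then increases strictly around the loop, which is absurd. In higher codimension a Jacobi field has no sign and there is no enclosed volume. The difficulty is not only technical: Morgan \cite{Mor} found a curve in $\R^4$ bounding a continuum of area minimizing unoriented surfaces. As far as we know, it has remained open whether the $6\pi$ theorem holds in $\R^n$ for any $n\geq 4$. We prove that it holds for all $n$, as the first case of a bound on the dimension of the solution set.

\subsection{Setup}

Let $\gamma:\R/2\pi\Z\to\R^n$ be a smooth embedding with image $\Gamma$, and let $D\subseteq\C$ be the unit disc, with $z=r\e^{i\theta}$. A dot denotes the complex bilinear product on $\C^n$. For a continuous function $\tau:\R\to\R$ with $\tau(\theta+2\pi)=\tau(\theta)+2\pi$, we let $X=X_\tau$ be the harmonic extension of $\e^{i\theta}\mapsto\gamma(\tau(\theta))$ and set $\Phi:=2X_z$. We call $X$ a \emph{minimal disc} spanning $\Gamma$ if $\tau$ is non-decreasing and $\Phi\cdot\Phi=0$.

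It is classical that $\tau$ is then strictly increasing and that $X$ is smooth on $\overline D$. If $\Gamma$ is real-analytic, $X$ extends analytically across $\partial D$. For these facts see \cite{Lewy,Hil,StBook}. The zeros of $\Phi$ in $\overline D$ are the \emph{branch points}, and $X$ is \emph{unbranched} if there are none, in the interior or on the boundary.

Let $M$ be the set of non-decreasing $\tau$ as above for which $\tau-\id$ belongs to $H^{1/2}(\R/2\pi\Z)$ and is \emph{normalized}, by which we mean $L^2$-orthogonal to $1$, $\cos\theta$ and $\sin\theta$. This is a convex set. The last two conditions say that the measure $\rd\tau$ has its conformal barycenter \cite{DE} at the origin, and the first one fixes the rotation. Hence
$$Z:=\{\tau\in M:\; X_\tau\mbox{ is a minimal disc}\}$$
contains exactly one representative of each minimal disc modulo conformal automorphisms of $D$.

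The energy is given by Douglas' formula
\begin{equation}
\label{douglas}
E(\tau):=\frac12\int_D|\nabla X_\tau|^2=\frac1{16\pi}\int_0^{2\pi}\!\!\int_0^{2\pi}\frac{|\gamma(\tau(\theta))-\gamma(\tau(\theta'))|^2}{\sin^2((\theta-\theta')/2)}\,\rd\theta\,\rd\theta'.
\end{equation}
Its $L^2$-gradient at a smooth $\tau$ is
$$\cG(\tau):=\gamma'(\tau)\cdot\Lambda(\gamma\circ\tau),$$
where $\Lambda\e^{ij\theta}=|j|\e^{ij\theta}$ is the Dirichlet-to-Neumann operator of $D$. On $\partial D$ we have
\begin{equation}
\label{zphi}
z\Phi=X_r-iX_\theta\quad\mbox{and}\quad \mathrm{Im}\,(z^2\Phi\cdot\Phi)=-2\tau'\cG(\tau).
\end{equation}
Therefore $\cG$ vanishes on $Z$. Conversely, $\cG(\tau)=0$ implies $\Phi\cdot\Phi=0$, whether or not $\tau$ is monotone.

\subsection{Main results}

\begin{thm*}
\label{sixpi}
Let $\Gamma\subseteq\R^n$ be a regular real-analytic Jordan curve with $\kappa(\Gamma)\leq 6\pi$. Then $\Gamma$ bounds only finitely many minimal discs, up to conformal reparametrization.
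\end{thm*}

Theorem \ref{sixpi} is a consequence of the following statement, which applies to curves of any total curvature.

\begin{thm*}
\label{dimthm}
Let $\Gamma\subseteq\R^n$ be a regular real-analytic Jordan curve. Then $Z$ is homeomorphic to a finite simplicial complex. If its dimension $k$ is positive, then
$$\kappa(\Gamma)>2\pi(k+2).$$
\end{thm*}

The proof of Theorem \ref{dimthm} is by contradiction, and has three steps. Assume that $\kappa(\Gamma)\leq 2\pi(k+2)$. In Section \ref{indexsec} we bound the index plus the nullity of a minimal disc by its total curvature. This forces the $k$-dimensional part of $Z$ to consist generically of local minima of $E$. In Section \ref{familysec} we show that this part is a cycle modulo $2$. The main point is that a family of minimal discs cannot terminate by losing the monotonicity of $\tau$ at a boundary branch point, see Lemma \ref{noends}. In Section \ref{morsesec} we show that the cycle is non-trivial in a sublevel set of $E$. Since $M$ is convex, Morse theory then requires a disc of index $k+1$ for a nearby curve, which the first step rules out.

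\begin{remark*}
The finite-dimensional analytic structure of $Z$ goes back to B\"ohme--Tomi \cite{BoTo}. Real-analytic sets are known to be cycles modulo $2$, see \cite{Sul}, but this does not apply directly to $Z$, which is also subject to the inequality $\tau'\geq 0$. Besides classical facts and standard subanalytic geometry, we use two results without proof: the genericity theorem of \cite{BT} and Struwe's Morse theory \cite{St84,StBook}. They are stated in Subsection \ref{recall}.
\end{remark*}

\begin{remark*}
We do not know whether the constants $2\pi(k+2)$ are optimal. In particular, we do not claim that there are analytic curves of total curvature close to $6\pi$ bounding infinitely many minimal discs.
\end{remark*}

\section{The second variation and an operator on the boundary}
\label{indexsec}

In this section we estimate the Morse index of a minimal disc $X$ in any codimension. We assume that $\Gamma$ is analytic or that $X$ is unbranched. In both cases $\Phi=P\Psi$, where $P$ is a polynomial with all its zeros in $\overline D$, and $\Psi\in C^\infty(\overline D,\C^n)$ is holomorphic and nowhere zero. We set $\varphi:=\log|\Psi|$ and
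$$\alpha(X):=\frac1{2\pi}\int|K|\,\rd A=\frac1{2\pi}\int_D\Delta\varphi=\frac1{2\pi}\int_0^{2\pi}\varphi_r\,\rd\theta,$$
where $K$ is the Gauss curvature. The geodesic curvature $\kappa_g$ of the boundary is the component of the curvature vector of $\Gamma$ along the conormal $\nu:=-X_r/|X_r|$. It satisfies $\kappa_g\rd s=(1+\partial_r\log|\Phi|)\rd\theta$. Integration gives the Gauss--Bonnet formula
\begin{equation}
\label{gb}
1+b(X)+\alpha(X)=\frac1{2\pi}\int_\Gamma\kappa_g\,\rd s\leq\frac{\kappa(\Gamma)}{2\pi}.
\end{equation}
Here $b(X)$ is the number of zeros of $P$ in $D$ plus half the number on $\partial D$. Zeros on $\partial D$ are zeros of $\tau'\geq0$ and have even order. So $b(X)\geq 1$ for a branched disc.

For a quadratic form $\mathfrak q$, we write $n_{\leq}(\mathfrak q)$ for the maximal dimension of a subspace on which $\mathfrak q\leq0$, that is, the index plus the nullity.

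\subsection{A Cauchy--Riemann equation with a spectral boundary condition}

Define
$$\cD v:=v_z-\varphi_zv\quad\mbox{and}\quad \overline{\cD}v:=v_{\bar z}+\varphi_{\bar z}v\quad\mbox{on }D,\qquad \cT:=-i\partial_\theta-\varphi_r\quad\mbox{on }\partial D.$$
The next lemma is H\"ormander's $L^2$-method \cite{Hor} with a boundary condition of Atiyah--Patodi--Singer type \cite{APS}. A first order operator along the boundary is used to count eigenvalues in a related way in \cite{FFGKS}, for the Pauli operator, and by Tang--Wang \cite{TW}, for the Dirichlet Laplacian.

\begin{lem}
\label{solve}
Set $m:=\lfloor\alpha(X)\rfloor$. There are $m$ complex linear functionals on $C^\infty(\overline D)$ with the following property. If they all vanish at $f\neq0$, then $\cD v=f$ has a solution $v\in C^\infty(\overline D)$ with
$$\frac12\int_D\Delta\varphi\,|v|^2<\int_D|f|^2.$$
\end{lem}

\begin{proof}
Pointwise, $|\cD v|^2-|\overline\cD v|^2=|v_z|^2-|v_{\bar z}|^2-\frac12\nabla\varphi\cdot\nabla|v|^2$. Integrating by parts, we obtain
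\begin{equation}
\label{bochner}
\int_D|\cD v|^2=\int_D|\overline\cD v|^2+\frac12\int_D\Delta\varphi\,|v|^2+\frac12\langle\cT v,v\rangle_{L^2(\partial D)}.
\end{equation}
Let $\chi$ be a real periodic function with $\chi'=\varphi_r-\alpha(X)$. The functions $\e^{ij\theta+i\chi}$, $j\in\Z$, form an eigenbasis of $\cT$ with eigenvalues $j-\alpha(X)$. These are positive exactly when $j>m$.

Write $i\chi-\varphi=g+\bar h$ on $\partial D$, with $g,h\in C^\infty(\overline D)$ holomorphic, and put $v=\e^{\varphi+\bar h}U$. The equation $\cD v=f$ becomes $U_z=\e^{-\varphi-\bar h}f$, which has a solution in $C^\infty(\overline D)$. After adding an antiholomorphic function, the Fourier coefficients of $U|_{\partial D}$ of order $j\leq 0$ vanish. For $j\geq1$, Stokes' theorem gives
$$\int_0^{2\pi}U\e^{-ij\theta}\rd\theta=2\int_D\bar z^{\,j-1}\e^{-\varphi-\bar h}f.$$
We take the right hand sides for $j=1,\ldots,m$ as our functionals. If they vanish, then $U|_{\partial D}$ only contains frequencies $j>m$, and so does $\e^{-g}U$. Since $v=\e^{i\chi}\e^{-g}U$ on $\partial D$, the boundary value of $v$ lies in the positive spectral subspace of $\cT$.

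Now \eqref{bochner} gives the non-strict inequality. Equality would mean that $\e^\varphi v$ is holomorphic and vanishes on $\partial D$. Then $v=0$, and hence $f=0$.
\end{proof}

\subsection{The index of the area}

The vectors $\Psi$ and $\overline\Psi$ are orthogonal and span the complexified tangent plane. The tangential and normal projections $\top$ and $\perp$ are therefore smooth on $\overline D$, also at branch points. For a smooth normal field $u$ vanishing on $\partial D$, the second variation of area is
$$\cQ(u):=\int_D|(\nabla u)^\perp|^2-|(\nabla u)^\top|^2.$$
Barbosa--do Carmo \cite{BdC} proved stability in $\R^n$ for $\alpha(X)<2/3$; see \cite{ASV} for an improvement in $\R^4$. We need a bound for all values of $\alpha(X)$. The proof uses Micallef's complex form of $\cQ$, see \cite{Mic}. Solving a Cauchy--Riemann equation whose right hand side is the second fundamental form is an idea of Ejiri--Micallef \cite{EM}.

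\begin{prop}
\label{areaindex}
It holds that $n_\leq(\cQ)\leq\alpha(X)$.
\end{prop}

\begin{proof}
Extend $\cQ$ to a hermitian form on complex normal fields. Since $u$ vanishes on $\partial D$, we have $\int|u_z|^2=\int|u_{\bar z}|^2$. Splitting both sides into tangential and normal parts, we find
$$\cQ(u)=4\int_D|(u_{\bar z})^\perp|^2-|(u_z)^\top|^2.$$
Set $\beta:=(\Psi')^\perp/|\Psi|$ and $f:=u\cdot\beta=\e^{-\varphi}u\cdot\Psi'$. As $\Psi'\cdot\Psi=0$, the tangential part of $\Psi'$ is a multiple of $\Psi$. It follows that
$$|\beta|^2=\partial_z\partial_{\bar z}\log|\Psi|^2=\tfrac12\Delta\varphi.$$
Differentiating $u\cdot\Psi=u\cdot\overline\Psi=0$ gives $u_z\cdot\overline\Psi=0$, $u_z\cdot\Psi=-u\cdot\Psi'$ and $u_{\bar z}\cdot\Psi=0$. Consequently,
$$|(u_z)^\top|=|f|\quad\mbox{and}\quad\overline\cD f=\e^{-\varphi}u_{\bar z}\cdot\Psi'=(u_{\bar z})^\perp\cdot\beta.$$

Suppose that the functionals of Lemma \ref{solve} vanish at $f$. If $f\neq0$, take $v$ as in that lemma. Since $f=0$ on $\partial D$,
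$$\|f\|^2=\langle f,\cD v\rangle=-\langle\overline\cD f,v\rangle\leq\|(u_{\bar z})^\perp\|\,\|\beta v\|\quad\mbox{and}\quad \|\beta v\|<\|f\|,$$
with norms in $L^2(D)$. Hence $\|(u_{\bar z})^\perp\|>\|f\|$, that is, $\cQ(u)>0$. If $f=0$ and $\cQ(u)\leq0$, then $(u_{\bar z})^\perp=0$, so $u_{\bar z}$ is a multiple of $\Psi$. In this case $u\wedge\Psi$ is holomorphic and vanishes on $\partial D$. Thus $u\wedge\Psi=0$, and $u=0$ because $u$ is normal.

We have shown that $\cQ$ is positive definite on a complex subspace of codimension at most $\lfloor\alpha(X)\rfloor$. If $\cQ\leq0$ on a real subspace, then $\cQ\leq 0$ on its complexification, and the proposition follows.
\end{proof}

\subsection{The index of the energy}

Let $\tau\in Z$. For a normalized periodic function $\xi$, let $Y_\xi$ be the harmonic extension of $\xi\gamma'(\tau)$. The Hessian of $E$ at $\tau$ is
$$\cH_\tau(\xi):=\int_D|\nabla Y_\xi|^2+\int_0^{2\pi}X_r\cdot\gamma''(\tau)\,\xi^2\,\rd\theta.$$
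It is the form of an elliptic first order operator with positive principal symbol. In particular, it has discrete spectrum and smooth eigenfunctions.

\begin{cor}
\label{energyindex}
If $X=X_\tau$ is unbranched, then $n_\leq(\cH_\tau)\leq\alpha(X)$.
\end{cor}

\begin{proof}
The area density of a map $W:D\to\R^n$ is $(\frac14|\nabla W|^4-4|W_z\cdot W_z|^2)^{1/2}$. We apply this to $W=X_{\tau+t\xi}=X+tY_\xi+O(t^2)$ for a smooth $\xi$. After composition with diffeomorphisms of $\overline D$, this variation fixes the boundary, so the second derivative of its area is $\cQ(Y_\xi^\perp)$. Therefore
$$\cH_\tau(\xi)=\cQ(Y_\xi^\perp)+8\int_D\frac{|X_z\cdot\partial_zY_\xi|^2}{|X_z|^2}.$$
By Proposition \ref{areaindex}, it remains to show that $\cH_\tau(\xi)\leq0$ and $Y_\xi^\perp=0$ imply $\xi=0$.

Write $Y_\xi=aX_z+\bar aX_{\bar z}$. Then $0=X_z\cdot\partial_zY_\xi=|X_z|^2\partial_z\bar a$, so $a$ is holomorphic. On $\partial D$ we have $a=iz\omega$ with the real function $\omega:=\xi/\tau'$. This forces $\omega\in\mathrm{span}(1,\cos\theta,\sin\theta)$. As $\xi$ is normalized, $\int\omega^2\tau'=\int\omega\xi=0$, and so $\xi=0$.
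\end{proof}

\section{Analytic families of minimal discs}
\label{familysec}

In this section we describe the set $Z$. From now on $\Gamma$ is real-analytic. After a dilation, we may assume that $\gamma$ is the parametrization by arc length $s$.

\subsection{Reduction to finite dimensions}

We first recall why the sets $\{\tau\in M:E(\tau)\leq c\}$ are compact in the uniform topology. By Helly's theorem, a sequence in such a set has a subsequence converging pointwise to a monotone $\tau$. By Fatou's lemma and \eqref{douglas}, $E(\tau)\leq c$, so $\gamma\circ\tau$ has no jumps. A jump of $\tau$ would thus have size $2\pi$, contradicting $\int\e^{i\theta}\rd\tau=0$. So $\tau$ is continuous, it lies in $M$, and the convergence is uniform.

On $Z$ we have $|X_r|=|X_\theta|=\tau'$ along $\partial D$. Hence $2E=\int_{\partial D} X\cdot X_r\leq2\pi\max|\gamma|$, and $Z$ is equicontinuous.

\begin{lem}
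\label{subanalytic}
The set $Z$ is a compact subanalytic subset of a finite-dimensional real-analytic manifold $\cN$ of functions $\tau$ with $\tau-\id$ normalized. The functions $\tau(\theta)$ and $\Lambda(\gamma\circ\tau)(\theta)$ are real-analytic on $\cN\times\R$. The branched discs form a closed subanalytic subset of $Z$.
\end{lem}

\begin{proof}
We start with a uniform version of Lewy's continuation argument \cite{Lewy}. Choose $\rho>0$ such that $\gamma$ is holomorphic with $|\gamma'|\leq2$ near $\{|\mathrm{Im}\,s|\leq\rho\}$. Let $\tau\in Z$ and put $L:=\max_{\overline D}|\Phi|=\sqrt2\max\tau'$. By \eqref{zphi} and $\cG(\tau)=0$,
$$\tau'(\theta)=\gamma'(\tau(\theta))\cdot i\e^{i\theta}\Phi(\e^{i\theta}).$$
This is a holomorphic differential equation for $\mathrm{Im}\,\theta\geq0$. Together with reflection in the real axis, it continues $\tau$ to the strip $|\mathrm{Im}\,\theta|\leq\rho/(2L)$, where $|\tau'|\leq2L$ and $|\mathrm{Im}\,\tau|\leq\rho$. Cauchy's estimate gives $|\tau''|\leq4L^2/\rho$ on $\R$. So $\tau'\geq L/2$ on an interval of length $\rho/(20L)$, on which $\tau$ increases by at least $\rho/40$. By equicontinuity, $L$ is bounded on $Z$.

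Put $\epsilon:=\rho/(4\sup_ZL)$. For $l=0,1$, let $\cA^l$ be the Banach algebra of periodic functions with the norm $\sum_j(1+|j|)^l\e^{\epsilon|j|}|\hat\xi_j|$. The set $Z-\id$ is bounded on the strip $|\mathrm{Im}\,\theta|\leq 2\epsilon$, hence compact in $\cA^1$. By the holomorphic functional calculus, $\cG$ is an analytic map from a neighborhood of $Z$ in $\id+\cA^1$ to $\cA^0$. Its derivative is
$$\rd\cG(\tau)=\Lambda+\gamma'(\tau)\cdot[\Lambda,\gamma'(\tau)]+\gamma''(\tau)\cdot X_r.$$
The last two terms are bounded on $\cA^0$, uniformly on $Z$, because $\big||j|-|j'|\big|\leq|j-j'|$.

Let $\Pi$ be the projection onto the frequencies $|j|>N$. For $N$ large, $\Pi\,\rd\cG(\tau):\Pi\cA^1\to\Pi\cA^0$ is invertible for all $\tau\in Z$. By the implicit function theorem, the real normalized solutions of $\Pi\cG=0$ near $Z$ form a finite-dimensional analytic manifold $\cN$. Finally,
$$Z=\{\tau\in\cN:\;(1-\Pi)\cG(\tau)=0\mbox{ and }\tau'(\theta)\geq0\mbox{ for all }\theta\in\R/2\pi\Z\},$$
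and the branched discs are those with $\Phi(z)=0$ for some $z\in\overline D$. Both quantifiers range over compact sets, so both sets are subanalytic.
\end{proof}

We use the basic theory of subanalytic sets freely: stratification, triangulation, Hardt's triviality theorem and the Puiseux parametrization of curves, see \cite{BM,DM}. In particular, $Z$ has a finite triangulation, which proves the first assertion of Theorem \ref{dimthm}. By compactness, the topology that $Z$ inherits from $\cN$ is the uniform topology.

\subsection{Families of branched discs}

The next lemma is a global form of uniqueness in Bj\"orling's problem.

\begin{lem}
\label{conormal}
If $\tau_0,\tau_1\in Z$ have the same conormal $\nu$ along an open arc of $\Gamma$, then $\tau_0=\tau_1$.
\end{lem}

\begin{proof}
The conormal $-X_r/\tau'$ is a bounded quotient of analytic functions of $\theta$, and is therefore analytic. Near any $s_0$, the parameter $\theta$ is an analytic function of $(s-s_0)^{1/p}$ for an odd $p$. By the identity theorem, the two conormals agree on all of $\Gamma$.

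Let $F_j$ be holomorphic near $\overline D$ with $\mathrm{Re}\,F_j=X_{\tau_j}$. Along the boundary, $\rd F_j=(\gamma'-i\nu)\rd s$. After adding an imaginary constant, we have $F_0(\e^{i\theta_0})=F_1(\e^{i\theta_1})$ whenever $\tau_0(\theta_0)=\tau_1(\theta_1)$.

The irreducible germs of complex curves in $\C^n$ form a disconnected Riemann surface, with Puiseux parametrizations as charts. The map $F_j$ lifts to a holomorphic map $\pi_j$ into it. Two irreducible germs that share a real arc coincide. So $\pi_0$ and $\pi_1$ map $\partial D$ homeomorphically onto the same Jordan curve $J$. Let $S$ be the component containing $J$. It is not compact, since it admits a non-constant holomorphic map to $\C^n$.

The number of $\pi_j$-preimages in $D$, with multiplicity, is locally constant on $S\setminus J$ and vanishes outside a compact set. It jumps by exactly one across $J$ at the image of an unbranched boundary point. Since $S\setminus J$ has at most two components, it has exactly two, and only one of them is relatively compact. Both $\pi_0$ and $\pi_1$ map $D$ biholomorphically onto that component. Thus $F_1=F_0\circ\pi_0^{-1}\circ\pi_1$, and the two discs differ by an automorphism of $D$.
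\end{proof}

For the rest of the paper we fix an integer $k\geq1$ and assume that
\begin{equation}
\label{hyp}
\kappa(\Gamma)\leq2\pi(k+2).
\end{equation}
We call $\tau\in Z$ \emph{exceptional} if $\int_\Gamma\kappa_g\rd s=2\pi(k+2)$. In that case $\nu=\gamma''/|\gamma''|$ wherever $\gamma''\neq0$. By Lemma \ref{conormal}, there is at most one exceptional disc. Let $Z^*\subseteq Z$ be the closed subanalytic set of discs that are branched or exceptional.

\begin{prop}
\label{branched}
It holds that $n_\leq(\cH_\tau)\leq k$ for $\tau\in Z\setminus Z^*$, and $\dim Z^*\leq k-1$.
\end{prop}

\begin{proof}
For a disc that is not exceptional, \eqref{gb} gives $b(X)+\alpha(X)<k+1$. The first statement now follows from Corollary \ref{energyindex}.

Suppose that $Z^*$ contains a $k$-dimensional analytic manifold $S$. We may assume that it avoids the exceptional disc. Then $b\geq1$ on $S$, so $n_\leq(\cQ)\leq k-1$ by Proposition \ref{areaindex}. For $\xi\in T_\tau S$, the smooth field $Y_\xi^\perp$ vanishes on $\partial D$ and solves the Jacobi equation away from the branch points. This is the Euler--Lagrange equation of $\cQ$, whose coefficients are smooth on $\overline D$. It therefore holds everywhere, and $\cQ(Y_\xi^\perp)=0$. Hence the map $\xi\mapsto Y_\xi^\perp$ has a non-trivial kernel on each tangent space of $S$.

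After shrinking $S$, there is a closed neighborhood $U\subseteq\overline D$ of a boundary point in which no disc of $S$ has a branch point. The maps $\xi\mapsto Y_\xi^\perp|_U$ depend smoothly on $\tau$. Where their rank is maximal, their kernels form a non-zero smooth subbundle of $TS$. Integrating a non-vanishing local section, we obtain a non-constant curve $\tau_t$ in $Z$ whose discs $X^t$ satisfy $\partial_tX^t=\rd X^t(V_t)$ on $U$. Here $V_t$ is a smooth vector field tangent to $\partial D$. Composed with the local flow of $-V_t$, the maps $X^t$ are independent of $t$. They thus have the same conormal along an arc of $\Gamma$, which contradicts Lemma \ref{conormal}.
\end{proof}

\subsection{Continuation through boundary branch points}

\begin{lem}
\label{noends}
Let $t\mapsto\tau_t\in\cN$ be real-analytic near $t=0$. Suppose that for all small $t>0$, $\tau_t$ belongs to $Z$ and is unbranched. Then $\tau_t\in Z$ for all $t$ near $0$.
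\end{lem}

\begin{proof}
By analyticity, $\cG(\tau_t)=0$ for all $t$, so the maps $X^t:=X_{\tau_t}$ are conformal. It suffices to show that $\tau_t'$ has no real zeros for small $t<0$, because $\tau_t'$ has mean value $1$. Consider the real-analytic map
$$A(t,\theta):=\big(X^t_r(\e^{i\theta}),X^t_\theta(\e^{i\theta})\big)\in\R^{2n}.$$
By conformality, $|A|=\sqrt2\,|\tau_t'|$. So all components of $A$ vanish at a real zero of $\tau_t'$.

Suppose that there are such zeros $(t_j,\theta_j)\to(0,\theta_*)$ with $t_j<0$. Then the zero set of the holomorphic extension of $A$ has positive dimension at $(0,\theta_*)\in\C^2$. It does not contain the line $t=0$, as $\tau_0'\not\equiv0$. Hence it contains a holomorphic curve through $(0,\theta_*)$ on which the function $t$ is non-constant, and therefore open. So for every small $t>0$ there is a complex $\theta$ near $\theta_*$ with $A(t,\theta)=0$.

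Since $A$ is real for real arguments, also $A(t,\bar\theta)=0$, and we may assume $\mathrm{Im}\,\theta\geq0$. The first identity in \eqref{zphi} persists for complex $\theta$. It shows that $\e^{i\theta}\in\overline D$ is a branch point of $X^t$, contrary to the assumption.
\end{proof}

\begin{prop}
\label{cycle}
If $\dim Z=k$, then the sum of the $k$-simplices of a subanalytic triangulation of $Z$ is a cycle modulo $2$.
\end{prop}

\begin{proof}
Let $\sigma$ be an open $(k-1)$-simplex, adjacent to $q$ simplices of dimension $k$. We must show that $q$ is even. Near a smooth point of $\sigma$, choose analytic coordinates $(x,y)$ on $\cN$ with $x\in\R^{k-1}$ and $\sigma=\{y=0\}$. By Hardt's theorem, the projection to $x$ is trivial over some open ball, compatibly with $Z$, $Z^*$ and $\sigma$. (For $k=1$ this step is void.)

Fix $x$ in that ball. The fiber $Z_x$ has dimension at most one, and $Z_x^*$ is finite by Proposition \ref{branched}. Moreover, $Z_x$ has exactly $q$ half-branches at $(x,0)$, since both numbers count the local components of $Z\setminus\sigma$ at that point.

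Each half-branch is one half of a unique irreducible real-analytic curve germ. That is, it equals $\{\tau_t:t>0\}$ for an injective analytic parametrization $t\mapsto\tau_t$ defined near $t=0$. The whole germ lies over $x$, and $\tau_t\notin Z^*$ for small $t>0$. By Lemma \ref{noends}, the other half $\{\tau_t:t<0\}$ is also a half-branch of $Z_x$. The half-branches thus come in pairs.
\end{proof}

\section{Cycles of minimal discs and Morse theory}
\label{morsesec}

In this section we assume, in addition to \eqref{hyp}, that $\dim Z=k$, and we derive a contradiction. Homology is taken with coefficients in $\Z/2$.

\subsection{Morse theory for generic curves}
\label{recall}

Let $\tilde\gamma:\R/2\pi\Z\to\R^N$ be a smooth embedding, with energy $\tilde E$ on $M$. We call $\tilde\gamma$ \emph{generic} if it bounds finitely many minimal discs, each of them unbranched and with non-degenerate Hessian on the normalized functions.

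\begin{thm}[B\"ohme--Tromba \cite{BT}]
\label{generic}
If $N\geq4$, every smooth embedding of the circle into $\R^N$ can be approximated in $C^2$ by generic smooth embeddings.
\end{thm}

\begin{thm}[Struwe, see \cite{St84} and {\cite[Chapter II, Sections 3--4]{StBook}}]
\label{handles}
Let $\tilde\gamma$ be generic. Give $M$ the topology of $H^{1/2}\cap C^0$ and set $\tilde M_a:=\{\tau\in M:\tilde E(\tau)<a\}$. If $a<a'$ are not energies of minimal discs, then $\tilde M_{a'}$ is homotopy equivalent to $\tilde M_a$ with one cell attached for each minimal disc with energy in $(a,a')$. The dimension of the cell is the Morse index of the Hessian.
\end{thm}

\subsection{A non-trivial class in a sublevel set}

By Proposition \ref{branched}, we can choose $\tau_*\in Z\setminus Z^*$ in an open $k$-simplex, such that $Z$ is an analytic manifold near $\tau_*$. Let $Z_0$ be the connected component of $\tau_*$ in $Z$, and let $[Z_0]$ be the sum of its $k$-simplices. By Proposition \ref{cycle}, this is a cycle. Since $\cG=0$ on $Z$, the energy is constant on each of finitely many connected smooth strata. It is therefore equal to a constant $c>0$ on $Z_0$.

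Let $W:=T_{\tau_*}Z$, and let $\ell(\tau)\in W$ be the $L^2$-orthogonal projection of $\tau-\tau_*$. Near $\tau_*$, the map $\ell$ restricts to a chart of $Z$.

\begin{lem}
\label{isolated}
If $\tau\in M$ satisfies $E(\tau)\leq c$ and $\|\tau-\tau_*\|_\infty$ is small enough, then $\tau\in Z_0$.
\end{lem}

\begin{proof}
The $k$-dimensional space $W$ lies in the kernel of $\cH_{\tau_*}$, and $n_\leq(\cH_{\tau_*})\leq k$. By ellipticity, there is a $c_0>0$ such that
$$\cH_{\hat\tau}(\xi)\geq c_0\|\xi\|_{H^{1/2}}^2\quad\mbox{for all normalized }\xi\perp W.$$
This holds first for $\hat\tau=\tau_*$, and then by continuity for all $\hat\tau\in Z$ near $\tau_*$. Given $\tau$, choose $\hat\tau\in Z$ near $\tau_*$ with $\ell(\hat\tau)=\ell(\tau)$. Then $\xi:=\tau-\hat\tau$ is normalized, orthogonal to $W$ and uniformly small.

Write $\gamma(\tau)=\gamma(\hat\tau)+\gamma'(\hat\tau)\xi+R$. Then $R=\frac12\gamma''(\hat\tau)\xi^2+O(|\xi|^3)$. As a function of $(\theta,\xi)$, the remainder satisfies $|\partial_\xi R|\leq C|\xi|$ and $|\partial_\theta R|\leq C\xi^2$. The double integral form of the norm therefore gives $\|R\|_{H^{1/2}}\leq C\|\xi\|_\infty\|\xi\|_{H^{1/2}}$. The energy is quadratic in $\gamma(\tau)$, and $\cG(\hat\tau)=0$. Expanding, we obtain
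$$E(\tau)=c+\tfrac12\cH_{\hat\tau}(\xi)+O\big(\|\xi\|_\infty\|\xi\|^2_{H^{1/2}}\big).$$
For small $\|\xi\|_\infty$, the inequality $E(\tau)\leq c$ forces $\xi=0$.
\end{proof}

\begin{prop}
\label{nontrivial}
There is a $\delta>0$ such that $[Z_0]$ is non-zero in the homology of $\{\tau\in M:E(\tau)\leq c+\delta\}$, equipped with the uniform topology.
\end{prop}

\begin{proof}
Let $B:=\{\|\tau-\tau_*\|_\infty\leq\eta\}$ and $\partial B:=\{\|\tau-\tau_*\|_\infty=\eta\}$. We take $\eta$ so small that Lemma \ref{isolated} applies on $B$ and $\ell$ is injective on $Z\cap B$. The compact sets
$$\{E\leq c+\delta\}\cap\partial B\cap\{|\ell|\leq\delta\},\qquad\delta>0,$$
then have empty intersection. So one of them is empty, and we fix that $\delta$.

Identify the sphere $S^k$ with the ball $\{w\in W:|w|\leq\delta\}$ whose boundary is collapsed to a base point. Define $f:\{E\leq c+\delta\}\to S^k$ by $f=\ell$ on $B\cap\{|\ell|\leq\delta\}$, and as the base point elsewhere. By the choice of $\delta$, the map $f$ is continuous. The only preimage of $0$ in $Z_0$ is $\tau_*$, where $f|_{Z_0}$ is a local homeomorphism. Hence $f_*[Z_0]\neq0$.
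\end{proof}

\subsection{Proofs of Theorems \ref{sixpi} and \ref{dimthm}}

To cover the case of equality in \eqref{hyp}, we need one more observation.

\begin{lem}
\label{shorten}
If $\Gamma$ is not planar, then $\gamma$ can be approximated in $C^\infty$ by embeddings of strictly smaller total curvature.
\end{lem}

\begin{proof}
The total curvature is the length of the curve $\gamma'$ in the unit sphere of its linear span $V$. By analyticity, no arc of $\gamma'$ lies in a great circle. An arbitrarily small smooth variation, supported where $\gamma''\neq0$, thus yields a shorter closed curve $T$ in that sphere. The operator $\int T\otimes T\,\rd s$ is uniformly invertible on $V$, and $\int T\rd s$ is small. So there is a small $w\in V$ with $\int_0^{2\pi}(1+w\cdot T)T\,\rd s=0$. A primitive of $(1+w\cdot T)T$ is a closed curve near $\gamma$, and its total curvature is the length of $T$.
\end{proof}

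\begin{proof}[Proof of Theorem \ref{dimthm}]
Suppose that $\dim Z=k\geq1$ and that \eqref{hyp} holds. A planar Jordan curve bounds only one minimal disc, namely the Riemann map, so $\Gamma$ is not planar. We regard $\R^n$ as a subspace of $\R^N$ with $N\geq4$. By Lemma \ref{shorten} and Theorem \ref{generic}, there are generic embeddings $\tilde\gamma$, arbitrarily $C^1$-close to $\gamma$, whose total curvature is strictly less than $2\pi(k+2)$. By \eqref{gb} and Corollary \ref{energyindex}, all their minimal discs have Morse index at most $k$.

Let $\delta$ be as in Proposition \ref{nontrivial}, and choose $\varepsilon>0$ with $(1+\varepsilon)c<(1-\varepsilon)(c+\delta)$. If $\tilde\gamma$ is close enough to $\gamma$ in $C^1$, the ratios of corresponding chords are uniformly close to $1$. Then \eqref{douglas} gives
$$(1-\varepsilon)E\leq\tilde E\leq(1+\varepsilon)E\quad\mbox{on }M.$$
Pick a number $a$ strictly between $(1+\varepsilon)c$ and $(1-\varepsilon)(c+\delta)$ that is not the energy of a minimal disc for $\tilde\gamma$. We have continuous inclusions
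$$Z_0\subseteq\tilde M_a\subseteq\{E\leq c+\delta\},$$
so $[Z_0]\neq0$ in $H_k(\tilde M_a)$ by Proposition \ref{nontrivial}.

On the other hand, the cone over $Z_0$ with vertex $\id$ is a compact subset of the convex set $M$. It lies in $\tilde M_{a'}$ for all large $a'$. Since $k\geq1$, it follows that $[Z_0]=0$ in $H_k(\tilde M_{a'})$. Thus $H_{k+1}(\tilde M_{a'},\tilde M_a)\neq0$. But by Theorem \ref{handles}, $\tilde M_{a'}$ arises from $\tilde M_a$ by attaching cells of dimension at most $k$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sixpi}]
If $\kappa(\Gamma)\leq6\pi$, Theorem \ref{dimthm} shows that $Z$ is a finite complex of dimension zero, that is, a finite set.
\end{proof}

\end{document}
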